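\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dir}{\operatorname{Dir}}

\begin{document}

\title[Weighted restriction and Calder\'on's problem]{Averaged weighted restriction estimates and application to Calder\'on's problem in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted Fourier restriction estimate for a randomly rotated sphere of codimension two, using refined Strichartz estimates and a description of the large values of the X-ray transform. We deduce that conductivities in $W^{1,5}$ on a Lipschitz domain of $\R^5$ are determined by their Dirichlet-to-Neumann maps, which is the five-dimensional case of Brown's conjecture.
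\end{abstract}

\maketitle

\section{Introduction}

This article concerns uniqueness in Calder\'on's inverse problem when the conductivity has only one derivative. Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. A \emph{conductivity} is a positive measurable function $\gamma$ on $\Omega$ such that $\gamma$ and $1/\gamma$ are bounded. Its Dirichlet-to-Neumann map is given by
$$
\langle\Lambda_\gamma a,b\rangle:=\int_\Omega\gamma\,\nabla u_a\cdot\nabla u_b\,dx,\qquad a,b\in H^{1/2}(\partial\Omega),
$$
where $u_a\in H^1(\Omega)$ solves $\dv(\gamma\nabla u_a)=0$ and has trace $a$. Calder\'on \cite{C} asked whether $\Lambda_\gamma$ determines $\gamma$. In the plane it always does \cite{AP}. In higher dimensions the following is expected (see \cite{BT,H}).

\begin{conjecture}[Brown]\label{conj}
Let $n\geq3$ and let $\gamma_1,\gamma_2\in W^{1,n}(\Omega)$ be conductivities. Then
$$
\Lambda_{\gamma_1}=\Lambda_{\gamma_2}\ \Rightarrow\ \gamma_1=\gamma_2 .
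$$
\end{conjecture}

Sylvester and Uhlmann \cite{SU} proved uniqueness for smooth conductivities. The regularity was lowered to $3/2$ derivatives in \cite{B96,PPU,BT}, to $C^1$ by Haberman and Tataru \cite{HT}, and to Lipschitz by Caro and Rogers \cite{CR}. Haberman \cite{H} proved Conjecture \ref{conj} for $n=3,4$. For $n=5$, after work of Haberman and of Ham, Kwon and Lee \cite{HKL}, the best result we know of is that of Ponce-Vanegas \cite{PV}, which requires $\gamma\in W^{s,5}$ for some $s>1$. To our knowledge, uniqueness in $W^{1,p}$ was not known for any finite $p$ in any dimension $n\geq5$. We settle the first open case of the conjecture.

\begin{theorem}\label{main}
Let $\Omega\subset\R^5$ be a bounded Lipschitz domain and let $\gamma_1,\gamma_2\in W^{1,5}(\Omega)$ be conductivities with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. Then $\gamma_1=\gamma_2$.
\end{theorem}

We prove nothing new for $n\geq 6$; see Subsection \ref{sec:tools}.

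By \cite{HT,H}, the problem reduces to a weighted $L^2$ estimate near a sphere of codimension two. For $\tau>0$, $e\in S^4$ and a distribution $q$ on $\R^5$, put
$$
\|u\|_{X_{\tau,e}}^2:=\int\Big(\big||\xi|^2-\tau^2\big|+\tau|\xi\cdot e|\Big)|\widehat u(\xi)|^2d\xi,\qquad
\|q\|_{\tau,e}:=\sup_{u,v}\frac{|\langle q,u\bar v\rangle|}{\|u\|_{X_{\tau,e}}\|v\|_{X_{\tau,e}}},
$$
where $u,v$ range over nonzero Schwartz functions. We will deduce Theorem \ref{main} from the next estimate.

\begin{theorem}\label{mult}
For all $\tau_0>0$ and all $f\in L^5(\R^5;\mathbb C^5)$,
$$
\frac1{\tau_0}\int_{\tau_0}^{2\tau_0}\int_{S^4}\|\dv f\|_{\tau,e}\,de\,d\tau\lesssim\|f\|_{5}.
$$
\end{theorem}

Its main case is a bilinear restriction estimate. Fix a small dyadic number $c_0$.

\begin{definition}
For $\tau\in[1,2]$, $e\in S^4$ and $0<\mu\leq c_0$, let $\cF_\mu=\cF_\mu(\tau,e)$ be the space of $u\in L^2(\R^5)$ with
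$$
\operatorname{supp}\widehat u\subset\{\xi:\ \big||\xi|-\tau\big|\leq\mu,\ |\xi\cdot e|\leq\mu\}.
$$
Write $\Dir(u):=\{\xi/|\xi|:\xi\in\operatorname{supp}\widehat u\}$. We call $u,v$ \emph{$\rho$-transverse} if $\Dir(u)$ and $\Dir(v)$ have diameter at most $\rho/10$, and $|\om\pm\om'|\geq\rho$ for all $\om\in\Dir(u)$, $\om'\in\Dir(v)$.
\end{definition}

\begin{theorem}\label{wt}
There are absolute constants $\eta_0,C_1>0$ with the following property. Let $\tau\in[1,2]$, $R\geq1/c_0$ and $R^{-1/2}\leq\rho\leq1$. Let $N_e(g)$ be the supremum of $|\int g\,u\bar v|$ over all $\rho$-transverse $u,v\in\cF_{1/R}(\tau,e)$ with $\|u\|_2,\|v\|_2\leq1$. Then
$$
\int_{S^4}N_e(g)\,de\lesssim\rho^{-C_1}R^{-1-\eta_0}\|g\|_{5}\qquad\text{for all }g\in L^5(\R^5).
$$
\end{theorem}

\begin{remark}
Let $\rho\sim1$. Bilinear restriction gives $N_e(g)\lessapprox R^{-4/5}\|g\|_5$ for each $e$, and the smoothing effect of the X-ray transform gains $R^{-1/5}$ on average. The resulting bound $R^{-1+\varepsilon}$ corresponds to the condition $s>1$ in \cite{PV}. The point of Theorem \ref{wt} is that $\eta_0$ is positive.
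\end{remark}

Our method comes from the work of Du, Guth, Ou, Wang, Wilson and Zhang \cite{DGOWWZ} on Falconer's problem. They obtained weighted restriction estimates by sorting the weight at scale $R^{1/2}$ and combining H\"older's inequality with the refined Strichartz estimates of Du, Guth and Li \cite{DGL}. We use the linear estimate of this kind in the form given by Carbery, Iliopoulou and Wang \cite{CIW}.

Compared with \cite{H,HKL,PV}, this has the advantage of showing where the weight has to be large for $N_e$ to be large. In our problem the weight is the average of $g$ along segments of length $R$ in the direction $e$. We show that, at the critical height and for most $e$, it is large only on a set of small volume and on a few slabs, which the waves cross transversally.

Section \ref{sec:pre} collects the linear estimates and derives Theorem \ref{main} from Theorem \ref{mult}. Section \ref{sec:RS} contains the linear and bilinear refined Strichartz estimates. Theorem \ref{wt} is proved in Section \ref{sec:wt}, and Theorem \ref{mult} in Section \ref{sec:mult}.

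\medskip
\noindent\textbf{List of notation.}

$A\lesssim B$ means $A\leq CB$ with $C$ depending only on fixed parameters. $A\lessapprox B$ means $A\leq C_\varepsilon R^\varepsilon B$ for every $\varepsilon>0$, where $R=1/\mu$ whenever $\mu$ is present. We write $\E$ for the average over $e$, or over all the parameters that are being averaged; it is read as an upper integral when applied to a supremum. The spectrum of a function is the support of its Fourier transform, and $m(D)$ is the Fourier multiplier with symbol $m$.

\section{Preliminaries}\label{sec:pre}

\subsection{Linear estimates}

\begin{lemma}\label{lin}
Let $u\in\cF_\mu$.
\begin{enumerate}
\item[(a)] $\|u\|_{10/3}\lesssim\mu^{7/10}\|u\|_2$ and $\|u\|_\infty\lesssim\mu\|u\|_2$.
\item[(b)] If $\theta\in S^4$ and $|\xi\cdot\theta|\gtrsim\rho$ on the spectrum of $u$, then for every slab $S$ with normal $\theta$ and thickness $L$,
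$$
\int_S|u|^2\lesssim\frac{L\mu}{\rho}\|u\|_2^2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=(x_1,x')$ with $x_1=x\cdot e$. The spectrum of $u(x_1,\cdot)$ is within $2\mu$ of the sphere of radius $\tau$ in $\R^4$. The Stein--Tomas theorem and Cauchy--Schwarz in the radius give $\|u(x_1,\cdot)\|_{10/3}\lesssim\mu^{1/2}\|u(x_1,\cdot)\|_2$. Bernstein's inequality in $x_1$ adds a factor $\mu^{1/5}$. The $L^\infty$ bound holds because the spectrum has volume $O(\mu^2)$.

For (b), each line parallel to $\theta$ meets the spectrum in a set of length $O(\mu/\rho)$. By Cauchy--Schwarz and Plancherel, the integral of $|u|^2$ over any hyperplane normal to $\theta$ is $\lesssim(\mu/\rho)\|u\|_2^2$.
\end{proof}

Let $\tau\in[1,2]$. For dyadic $\mu\leq c_0$, let $u_\mu$ be the part of $u$ with frequencies satisfying $\mu/2<\max(||\xi|-\tau|,|\xi\cdot e|)\leq\mu$. Put $u_{\rm lo}=\sum_\mu u_\mu$ and $u_{\rm hi}=u-u_{\rm lo}$. By Lemma \ref{lin}(a),
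\begin{equation}\label{dec}
\mu^{1/2}\|u_\mu\|_2+\mu^{-1/5}\|u_\mu\|_{10/3}+\|u_{\rm lo}\|_{W^{1,10/3}}+\|u_{\rm hi}\|_{H^1}\lesssim\|u\|_{X_{\tau,e}}.
\end{equation}
By Sobolev embedding and scaling, for every $\tau$ we have $X_{\tau,e}\subset H^1_{\rm loc}$ continuously. Moreover, for a fixed ball $B$ and large $\tau$,
\begin{equation}\label{emb}
\|u\|_{10/3}\lesssim\|u\|_{X_{\tau,e}},\qquad \|u\|_{L^2(B)}\lesssim\tau^{-1/5}\|u\|_{X_{\tau,e}}.
\end{equation}
For the second bound, rescale to the unit sphere, estimate the pieces with $\mu\leq1/\tau$ in $L^{10/3}$, and estimate the rest in $L^2$.

\subsection{Averaging}
Fix an even Schwartz function $\phi$ on $\R$ with $\widehat\phi=1$ on $[-2,2]$ and $\operatorname{supp}\widehat\phi\subset[-4,4]$. Define
$$
A_{e,\nu}g(x):=\int g(x-se)\,\nu\phi(\nu s)\,ds .
$$
This is the multiplier with symbol $\widehat\phi(\xi\cdot e/\nu)$, and it is bounded on $L^\infty$. For $u,v\in\cF_\nu$,
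\begin{equation}\label{Ae}
\int g\,u\bar v=\int(A_{e,\nu}g)\,u\bar v .
\end{equation}
For fixed $\xi$, the set of $e$ with $|\xi\cdot e|\leq4\nu$ has measure $\lesssim\nu/|\xi|$. As in \cite{H}, we turn such bounds into $L^p$ estimates by interpolation.

\begin{lemma}\label{avg}
Let $m_\kappa$ be symbols, depending on $(\tau,e)$, whose kernels have total mass $O(1)$. If $\E\sum_\kappa|m_\kappa(\xi)|^2\leq A$ for all $\xi$, then
$$
\E\sum_\kappa\|m_\kappa(D)g\|_p^p\lesssim A\|g\|_p^p,\qquad 2\leq p<\infty .
$$
\end{lemma}

\begin{proof}
Interpolate between Plancherel's theorem and the $L^\infty$ bound.
\end{proof}

\subsection{The approach of Haberman and Tataru}
The following reduction is essentially that of \cite{B96,HT,H}. We give the proof in the form we need.

\begin{proposition}
Theorem \ref{mult} implies Theorem \ref{main}.
\end{proposition}

\begin{proof}
\emph{Step 1: an integral identity.} On a Lipschitz domain, the trace of a conductivity in $W^{1,1}$ is determined by its Dirichlet-to-Neumann map \cite{B01}. So $\gamma_1,\gamma_2$ have the same trace. We extend them to conductivities in $W^{1,5}_{\rm loc}(\R^5)$ that agree outside $\Omega$ and equal $1$ outside a ball. Put
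$$
f_j=\tfrac12\nabla\log\gamma_j\in L^5,\qquad q_j=\dv f_j+|f_j|^2 .
$$
By Sobolev embedding, multiplication by $\gamma_j^{\pm1/2}$ preserves $H^1_{\rm loc}$, and $\langle q_j,UV\rangle$ is a continuous bilinear form on $H^1_{\rm loc}$. We have
\begin{equation}\label{liou}
\gamma_j\nabla(\gamma_j^{-1/2}U)\cdot\nabla(\gamma_j^{-1/2}V)=\nabla U\cdot\nabla V+|f_j|^2UV-f_j\cdot\nabla(UV).
\end{equation}

Let $U_j\in H^1_{\rm loc}$ solve $\Delta U_j=q_jU_j$. By \eqref{liou}, $\gamma_j^{-1/2}U_j$ solves the conductivity equation for $\gamma_j$. The trace $a_i$ of $\gamma_j^{-1/2}U_i$ on $\partial\Omega$ does not depend on $j$. Hence, for $U=U_1$ and $V=U_2$, the integral of \eqref{liou} over $\Omega$ equals $\langle\Lambda_{\gamma_j}a_1,a_2\rangle$, which is the same for $j=1,2$. Since $f_1=f_2$ outside $\Omega$,
\begin{equation}\label{ales}
\langle q_1-q_2,U_1U_2\rangle=0 .
\end{equation}

\emph{Step 2: two small quantities.} For orthonormal $e,e'$ put $\zeta=\tau(e+ie')$. The symbol of $\Delta_\zeta=\Delta+2\zeta\cdot\nabla$ is
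$$
p_\zeta(\xi)=(\zeta+i\xi)\cdot(\zeta+i\xi)=\tau^2-|\xi+\tau e'|^2+2i\tau\,\xi\cdot e .
$$
Let $X_\zeta^\pm$ be the spaces with norms $\||p_\zeta|^{\pm1/2}\widehat u\|_2$. Up to a modulation, $X^+_\zeta$ is $X_{\tau,e}$. So multiplication by $q$ maps $X^+_\zeta$ to $X^-_\zeta$ with norm $\lesssim\|q\|_{\tau,e}$.

Choose $\tau\in[\tau_0,2\tau_0]$ and $(e,e')$ uniformly at random. We claim that
\begin{equation}\label{small}
\E\|q_j\|_{\tau,e}\to0,\qquad\E\|q_j\|^2_{X^-_\zeta}\to0\qquad(\tau_0\to\infty).
\end{equation}
For the first limit, approximate $f_j$ in $L^5$ and $|f_j|^2$ in $L^{5/2}$ by test functions. Theorem \ref{mult} and the first bound in \eqref{emb} control the errors uniformly in $\tau_0$. The second bound in \eqref{emb} handles the test functions.

For the second limit, note that $(e\cdot\xi,e'\cdot\xi)/|\xi|$ has a bounded density on the unit disc. Therefore
$$
\E|p_\zeta(\xi)|^{-1}\lesssim\min\big((\tau_0|\xi|)^{-1},|\xi|^{-2}\big).
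$$
Since $q_j\in H^{-1}$ has compact support, $\int|\widehat{q_j}|^2|\xi|^{-2}<\infty$, and dominated convergence applies.

\emph{Step 3: conclusion.} Fix $k_0\neq0$. Let $(e_1,e_2,e_3)$ be a random orthonormal triple, let $k=|k_0|e_3$, and put
$$
\zeta_{1},\zeta_2=\pm\tau e_1+i\Big(-\tfrac k2\pm\sqrt{\tau^2-|k|^2/4}\;e_2\Big).
$$
Each $\zeta_j$ is distributed like $\zeta$ in Step 2, and $\zeta_1+\zeta_2=-ik$. Let $\varepsilon>0$ be small. For large $\tau_0$, \eqref{small} lets us choose the parameters so that $|k-k_0|<\varepsilon$ and all the quantities $\|q_i\|_{\tau,\pm e_1}$, $\|q_i\|_{X^-_{\zeta_j}}$ are less than $\varepsilon$.

The map $\Delta_{\zeta_j}:X^+_{\zeta_j}\to X^-_{\zeta_j}$ is an isometric isomorphism. So a Neumann series gives $\psi_j$ with $\Delta_{\zeta_j}\psi_j=q_j(1+\psi_j)$ and $\|\psi_j\|_{X^+_{\zeta_j}}\lesssim\varepsilon$. Insert $U_j=e^{\zeta_j\cdot x}(1+\psi_j)$ in \eqref{ales}. With $q=q_1-q_2$,
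$$
-\widehat q(k)=\langle q,e^{-ik\cdot x}(\psi_1+\psi_2+\psi_1\psi_2)\rangle .
$$
We have $p_{\zeta_2}(\xi)=p_{\zeta_1}(k-\xi)$. Hence the term with $\psi_1$ is $\lesssim\|q\|_{X^-_{\zeta_2}}\|\psi_1\|_{X^+_{\zeta_1}}$, and symmetrically for $\psi_2$. The same identity shows that $e^{ik\cdot x}\overline{\psi_2}$ has norm $\lesssim\varepsilon$ in $X^+_{\zeta_1}$, so the last term is $\lesssim\varepsilon^3$. Thus $|\widehat q(k)|\lesssim\varepsilon^2$. As $\widehat q$ is continuous, $\widehat q(k_0)=0$, and so $q_1=q_2$.

Finally, $w=\frac12\log(\gamma_1/\gamma_2)$ has compact support and satisfies $\Delta w+(f_1+f_2)\cdot\nabla w=0$. Testing against $(\gamma_1\gamma_2)^{1/2}w$ gives $\int(\gamma_1\gamma_2)^{1/2}|\nabla w|^2=0$. Hence $w=0$.
\end{proof}

\section{Linear and bilinear refined Strichartz estimates\\ in codimension two}\label{sec:RS}

We quote the following weighted estimate. It is a consequence of the refined decoupling theorem \cite{GIOW}, which rests on \cite{BD}.

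\begin{theorem}[{\cite[Theorem 1.2]{CIW}} for $S^3\subset\R^4$]\label{CIW}
For all $h\in L^2(S^3)$, all weights $W\geq0$ and all balls $B_R\subset\R^4$ of radius $R\geq1$,
$$
\int_{B_R}|\widehat{h\,d\sigma}|^2W\lessapprox\sup_T\Big(\int_TW^{5/2}\Big)^{2/5}\|h\|_2^2 .
$$
Here $T$ ranges over tubes of radius $R^{1/2}$ and length $R$ with direction in $\operatorname{supp}h$.
\end{theorem}

Let $u\in\cF_\mu$ and $R=1/\mu$. A \emph{$u$-plate} is a product $P=I\times T$. Here $I$ is an interval of length $R$ in $\R e$, and $T\subset e^\perp$ is a tube of radius $R^{1/2}$ and length $R$ whose direction is within $C\mu$ of $\Dir(u)$. Thus $|P|\sim R^{7/2}$.

\begin{corollary}[Linear weighted $L^2$ estimate]\label{linW}
For $u\in\cF_\mu$ and $W\geq0$,
$$
\int|u|^2W\lessapprox\sup_{P\ u\text{-plate}}\Big(\frac1{|P|}\int_PW^{5/2}\Big)^{2/5}\|u\|_2^2 .
$$
\end{corollary}

\begin{proof}
Tile $\R^5=\R e\times e^\perp$ by cubes $B=I\times B'$ of side $R$. Choose functions $\chi_B$ with spectrum in $B(0,\mu)$ such that $|\chi_B|\geq1$ on $B$ and $\sum_B|\chi_B|^2\lesssim1$. Write $\xi=(\xi_1,r\om)$ with $\om\in S^3$, and put $h_{\xi_1,r}(\om)=\widehat{\chi_Bu}(\xi_1,r\om)$. The pair $(\xi_1,r)$ ranges over a set of area $O(\mu^2)$. By Cauchy--Schwarz,
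$$
|\chi_Bu(x)|^2\lesssim\mu^2\iint|\widehat{h_{\xi_1,r}\,d\sigma}(-rx')|^2\,d\xi_1dr .
$$
Let $\overline W(x')$ be the mean of $W(\cdot,x')$ over $I$. Theorem \ref{CIW}, after a dilation by $r\sim1$, gives
$$
\int_B|u|^2W\lessapprox\mu\,\sup_T\Big(\int_T\overline W^{5/2}\Big)^{2/5}\|\chi_Bu\|_2^2 .
$$
Now use $\mu|T|^{2/5}\sim1$ and Jensen's inequality in $x_1$, and sum over $B$.
\end{proof}

Bilinear estimates for neighborhoods of two different thicknesses were introduced in \cite{PV}, extending Tao's theorem \cite{T}. The ones we need follow quickly from Corollary \ref{linW}.

\begin{corollary}[Bilinear weighted estimates]\label{bil}
Let $\mu\leq\nu\leq c_0$ and $\nu^{1/2}\leq\rho\leq1$. Let $u\in\cF_\mu$ and $v\in\cF_\nu$ be $\rho$-transverse, with $\|u\|_2,\|v\|_2\leq1$. Then
\begin{equation}\label{bil1}
\|uv\|_{5/4}\lessapprox(\mu^3\nu/\rho)^{1/5}.
\end{equation}
If $\mu=\nu$, then also
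\begin{equation}\label{bil2}
\|uv\|_{7/5}\lessapprox(\mu^4/\rho)^{2/7}.
\end{equation}
\end{corollary}

\begin{proof}
Let $Y$ be a set of finite measure and put $\lambda=\mu^3\nu|Y|/\rho$. We will prove
\begin{equation}\label{weak}
\int_Y|uv|\lessapprox\lambda^{1/5},\qquad\text{and}\qquad\int_Y|uv|\lessapprox\lambda^{2/7}\ \text{ if }\mu=\nu .
\end{equation}
These are the weak-type forms of \eqref{bil1} and \eqref{bil2}. Since $\|uv\|_1\leq1$ and $\|uv\|_\infty\lesssim\mu\nu$, only $O(\log R)$ dyadic levels of $|uv|$ matter, so they imply the strong forms. The same two trivial bounds allow us to assume $\lambda\leq1$ and $|Y|\geq1$.

Let $P$ be a $u$-plate with long directions $e$ and $\om$. By transversality, and because $\nu\ll\rho$, a point of $\Dir(v)$ lies at distance at least $\rho/2$ from the plane spanned by $e$ and $\om$. Let $\theta$ be the direction of its component orthogonal to this plane. Then $|\xi\cdot\theta|\gtrsim\rho$ on the spectrum of $v$, and $P$ has width $O(R^{1/2})$ in the direction $\theta$. Lemma \ref{lin}(b) gives
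\begin{equation}\label{cross}
\int_P|v|^2\lesssim\mu^{-1/2}\nu/\rho .
\end{equation}

Let $J\lesssim\log R$ be the least integer with $2^J\lambda\geq1$. We split $Y$ into sets $Y_0,\dots,Y_J$. At stage $j<J$, the part of $Y$ not yet removed has density at most $2^{-j}$ in every $u$-plate. As long as some $u$-plate $P$ contains more than $2^{-j-1}|P|$ of the remaining set, we remove that portion and add it to $Y_j$. This stops after at most $2^{j+1}|Y|/|P|$ steps. What is left after the last stage is $Y_J$. By Corollary \ref{linW} and \eqref{cross},
\begin{equation}\label{Yj}
\|u\|_{L^2(Y_j)}\lessapprox2^{-j/5},\qquad\|v\|_{L^2(Y_j)}\lesssim\min(1,2^j\lambda)^{1/2},\qquad0\leq j\leq J .
\end{equation}
Hence $\int_{Y_j}|uv|\lessapprox2^{-j/5}(2^j\lambda)^{1/5}=\lambda^{1/5}$, which proves the first part of \eqref{weak}.

If $\mu=\nu$, we can exchange $u$ and $v$ and obtain a second splitting $Y=\bigcup_kY_k'$. On $Y_j\cap Y'_k$ each function has two bounds. Their geometric means with weights $5/7$ and $2/7$ are
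$$
\|u\|_{L^2(Y_j\cap Y_k')}\lessapprox2^{-j/7}(2^k\lambda)^{1/7},\qquad
\|v\|_{L^2(Y_j\cap Y_k')}\lessapprox2^{-k/7}(2^j\lambda)^{1/7}.
$$
The product is $\lambda^{2/7}$, and there are $O(\log^2R)$ pairs $(j,k)$.
\end{proof}

\section{Averaged weighted estimates:\\ proof of Theorem \ref{wt}}\label{sec:wt}

In this section $\tau$ is fixed and $R$ is large. We write $\de=R^{-1/2}$ and $A_e=A_{e,1/R}$. The letter $c$ denotes a small absolute constant. The small constant $\al>0$ is fixed in Subsection \ref{sec:end}, and the constants in $O(\al)$ do not depend on it.

The main case is that of a bounded weight of critical $L^2$ mass.

\begin{proposition}\label{crit}
Let $\rho\geq R^{-\al}$ and $\rho/2\leq|\xi_0|\leq5$. Suppose that $F$ has spectrum in $B(\xi_0,c\rho^2)$, and that
$$
\|F\|_\infty\leq1,\qquad\|F\|_2^2\leq R^{5+\al}.
$$
Then $\E N_e(F)\lessapprox R^{-\al/5}$.
\end{proposition}

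\subsection{Reduction to the critical height}
We first deduce Theorem \ref{wt} from Proposition \ref{crit}. Put $\beta=\al/10$, $\eta_0=\beta/3$ and $C_1=\max(11,2/\al)$, and let $\|g\|_5=1$. Since $N_e(g)\lesssim1$ by Lemma \ref{lin}(a), we may assume $\rho\geq R^{-\al}$.

For $\rho$-transverse $u,v$, the spectrum of $u\bar v$ lies in $\{\rho/2\leq|\xi|\leq5\}$. Cover this set by $O(\rho^{-10})$ balls $B(\xi_0,c\rho^2)$ centered in it, and take a smooth partition of unity. Fix one member $\chi$ of the partition. Its kernel has $L^1$ norm $O(1)$. Split $g=g_1+g_2+g_3$ according to whether
$$
|g|\leq R^{-1-\beta},\qquad R^{-1-\beta}<|g|\leq R^{-1+\beta},\qquad|g|>R^{-1+\beta}.
$$

For the first part, $N_e(\chi(D)g_1)\leq\|\chi(D)g_1\|_\infty\lesssim R^{-1-\beta}$.

For the second, $\|g_2\|_2^2\leq R^{3+3\beta}$. So a constant multiple of $R^{1-\beta}\chi(D)g_2$ satisfies the hypotheses of Proposition \ref{crit}, and
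$$
\E N_e(\chi(D)g_2)\lessapprox R^{-1+\beta-\al/5}=R^{-1-\beta}.
$$

For the third, $\|g_3\|_{7/2}^{7/2}\leq R^{3(1-\beta)/2}$. Use \eqref{Ae}, \eqref{bil2}, and Lemma \ref{avg} with $A\sim(R\rho)^{-1}$:
$$
\E N_e(\chi(D)g_3)\lessapprox(R^4\rho)^{-2/7}(R\rho)^{-2/7}\|g_3\|_{7/2}\leq\rho^{-4/7}R^{-1-3\beta/7}.
$$
Summing over $\chi$ proves Theorem \ref{wt}.

\subsection{Large values of the X-ray transform}
From now on $F$ is as in Proposition \ref{crit}. A \emph{cube} is a lattice cube $Q$ of side $R^{1/2}$, with center $x_Q$.

\begin{lemma}\label{xray}
There are sets $Y_e,Z_e\subset\R^5$, $e\in S^4$, with the following properties.
\begin{enumerate}
\item[(i)] If a cube $Q$ is not contained in $Y_e\cup Z_e$, then $\int_Q|A_eF|^2\lesssim R^{-\al}|Q|$.
\item[(ii)] $\E|Y_e|\lesssim R^{4-1/80+O(\al)}$.
\item[(iii)] $Z_e$ is a union of $n(e)$ slabs of thickness $O(R^{1/2+2\al})$, whose normals are within $O(c\rho)$ of $\xi_0/|\xi_0|$, and $\E\,n(e)\lesssim R^{3/10+O(\al)}$.
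\end{enumerate}
\end{lemma}

The proof occupies the next three subsections. The two counting arguments are $L^2$ arguments in the manner of C\'ordoba \cite{Co}.

\subsection{Local energies}
Let $\varphi$ be a Schwartz function with spectrum in the unit ball and $|\varphi|\geq1$ on $[-1,1]^5$. Put $\varphi_x(y)=\varphi(\de(y-x))$ and
$$
a(Q,e):=R^{-5/2}\|\varphi_{x_Q}A_eF\|_2^2 .
$$
We call $Q$ \emph{active} for $e$ if $a(Q,e)\geq R^{-\al}$. Inactive cubes satisfy the inequality in (i).

Each $\varphi_xF$ has spectrum in $B(\xi_0,2c\rho^2)$. Take a maximal $\de$-separated set $\{\theta\}$ of directions of points of this ball. All of them are within $O(c\rho)$ of $\xi_0/|\xi_0|$. Partition the ball into sectors $S_\theta$, so that directions of points of $S_\theta$ are within $\de$ of $\theta$. Define
$$
E_{Q,\theta}:=R^{-5/2}\sup_{x\in Q}\int_{S_\theta}|\widehat{\varphi_xF}|^2,\qquad E_Q:=\sum_\theta E_{Q,\theta}.
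$$
Apply the Sobolev inequality in $x\in Q$, and then Plancherel's theorem. This bounds $E_Q$ by a constant times the mean over $x\in Q$ of $R^{-5/2}\sum_{|j|\leq3}\|(\partial^j\varphi)_xF\|_2^2$. Therefore
\begin{equation}\label{energy}
E_Q\lesssim1,\qquad\sum_QE_Q\lesssim R^{-5/2}\|F\|_2^2\leq R^\al\de^{-5}.
\end{equation}

Let $\{\om\}$ be a maximal $\de$-separated subset of $S^4$, and let $\om(e)$ be a point of it nearest to $e$. Write $\theta\perp\om$ if $|\theta\cdot\om|\leq CR^\al\de$. Let $T(Q,\om)$ be the set of cubes that meet
$$
\{x_Q+se:\ |s|\leq R^{1+\al},\ |e-\om|\leq\de\}.
$$
It has at most $R^{O(\al)}\de^{-1}$ elements. For fixed $\om$, each cube belongs to at most $R^{O(\al)}\de^{-1}$ of the sets $T(Q,\om)$.

The spectrum of $\varphi_xA_eF$ lies in $\{|\xi\cdot e|\leq2\de\}$. Since $|\xi|\gtrsim\rho\geq R^{-\al}$ there, it meets only sectors with $\theta\perp\om(e)$. Also,
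$$
|\widehat{\varphi_xA_eF}(\xi)|\leq\int|\widehat{\varphi_{x-se}F}(\xi)|\,R^{-1}|\phi(s/R)|\,ds .
$$
Apply Minkowski's inequality on each sector. The range $|s|>R^{1+\al}$ is negligible by the first bound in \eqref{energy}, and $x-se$ stays in a given cube for a set of $s$ of length $O(R^{1/2})$. So, with $\om=\om(e)$,
\begin{equation}\label{coarse}
a(Q,e)\lesssim\sum_{\theta\perp\om}\Big(\de\sum_{Q'\in T(Q,\om)}E_{Q',\theta}^{1/2}\Big)^2+R^{-100}.
\end{equation}

Call a pair $(Q,\theta)$ \emph{light} if $E_{Q,\theta}\leq\de^{1/10}$, and \emph{heavy} otherwise. By \eqref{energy},
\begin{equation}\label{heavy}
\#\{\text{heavy pairs}\}\lesssim R^\al\de^{-51/10}.
\end{equation}
For each $\theta$, tile $\R^5$ by boxes with one side of length $R^{1/2}$ in the direction $\theta$ and four sides of length $R$. Assign $(Q,\theta)$ to the box of this tiling that contains $x_Q$. A box is \emph{rich} if more than $\de^{-7/2}$ heavy pairs are assigned to it, and \emph{poor} otherwise. There are $\lesssim R^\al\de^{-8/5}$ rich boxes, over all $\theta$.

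Let $Z_e$ be the union of the $CR^{1/2+2\al}$-neighborhoods of the central hyperplanes of the rich boxes with $\theta\perp\om(e)$. For given $\theta$, this relation holds for a set of $e$ of measure $\lesssim R^\al\de$. So $\E\,n(e)\lesssim R^{2\al}\de^{-3/5}$, which is (iii). Let $Y_e$ be the union of the cubes that are active for $e$ and not contained in $Z_e$. Then (i) holds, and it remains to prove (ii).

Suppose that $\theta\perp\om(e)$, that $Q'\in T(Q,\om(e))$, and that $(Q',\theta)$ is assigned to a rich box. Then $|(x_Q-x_{Q'})\cdot\theta|\lesssim R^{1/2+2\al}$, so $Q\subset Z_e$. Hence \eqref{coarse} shows that every cube $Q\subset Y_e$ satisfies
\begin{equation}\label{b12}
b_1(Q,\om(e))+b_2(Q,\om(e))\gtrsim R^{-\al}.
\end{equation}
Here $b_1(Q,\om)$ is the sum in \eqref{coarse} restricted to light pairs $(Q',\theta)$, and $b_2(Q,\om)$ is the same sum restricted to heavy pairs in poor boxes.

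\subsection{The light and heavy contributions}
We claim that
\begin{equation}\label{count}
\sum_{Q,\om}b_1(Q,\om)^2+\sum_{Q,\om}b_2(Q,\om)\lesssim R^{O(\al)}\de^{-8+1/40}.
\end{equation}

For the light pairs, let $H(Q',\om)$ be the sum of $E_{Q',\theta}$ over the $\theta\perp\om$ for which $(Q',\theta)$ is light. Two applications of Cauchy--Schwarz give
$$
b_1(Q,\om)^2\lesssim R^{O(\al)}\de\sum_{Q'\in T(Q,\om)}H(Q',\om)^2 .
$$
Hence $\sum_{Q,\om}b_1^2\lesssim R^{O(\al)}\sum_{Q',\om}H(Q',\om)^2$. The directions $\theta$ lie in a small cap, so
$$
\#\{\om:\ \theta\perp\om,\ \theta'\perp\om\}\lesssim R^{2\al}\de^{-3}\frac{\de}{\de+|\theta-\theta'|}.
$$
Fix $Q'$ and $\theta$, and separate the $\theta'$ with $|\theta-\theta'|\leq L\de$ from the others. With $L=\de^{-1/40}$,
$$
\sum_{\theta':\,(Q',\theta')\text{ light}}E_{Q',\theta'}\frac{\de}{\de+|\theta-\theta'|}\lesssim\de^{1/10}L^3+L^{-1}\lesssim\de^{1/40}.
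$$
Thus $\sum_\om H(Q',\om)^2\lesssim R^{2\al}\de^{-3+1/40}E_{Q'}$. Summing in $Q'$ with \eqref{energy} gives the bound for $b_1$.

For the heavy pairs, we use $E_{Q',\theta}\lesssim1$ and expand the square:
$$
\sum_{Q,\om}b_2\lesssim\de^2\sum_\theta\sum_{Q',Q''}\#\{(Q,\om):\ \theta\perp\om,\ Q',Q''\in T(Q,\om)\}.
$$
The inner sum runs over cubes for which $(Q',\theta)$ and $(Q'',\theta)$ are heavy and lie in poor boxes. Put $\ell=1+\de|x_{Q'}-x_{Q''}|$. An admissible $\om$ lies in one of two caps of radius $O(R^\al/\ell)$, and within $O(R^\al\de)$ of $\theta^\perp$. So there are at most $R^{O(\al)}(\de\ell)^{-3}$ choices of $\om$, and for each of them at most $R^{O(\al)}\de^{-1}$ choices of $Q$.

Given $(Q',\theta)$, the count vanishes unless $(Q'',\theta)$ is assigned to one of $R^{O(\al)}$ boxes. In each box, the number of cubes with $\ell\leq t$ is $O(t^4)$. Therefore the sum of $\ell^{-3}$ over at most $\de^{-7/2}$ cubes of a box is $\lesssim(\de^{-7/2})^{1/4}$. Together with \eqref{heavy}, this gives
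$$
\sum_{Q,\om}b_2\lesssim R^{O(\al)}\,\de^2\cdot\de^{-51/10}\cdot\de^{-4}\cdot\de^{-7/8}=R^{O(\al)}\de^{-8+1/40}.
$$
This proves \eqref{count}.

\subsection{Oscillation along a tube}
The estimate \eqref{coarse} sees $e$ only up to an error $\de$. We gain another factor $\de$ by letting $e$ vary within a cap. For all $Q$ and $\om$, we claim that
\begin{equation}\label{fine}
\int_{|e-\om|\leq\de}a(Q,e)\,de\lesssim R^{O(\al)}\de^5 .
\end{equation}

Let $F_1$ be the restriction of $F$ to the $R^{1/2+2\al}$-neighborhood of the segment $\{x_Q+s\om:|s|\leq R^{1+\al}\}$. Then $\|F_1\|_2^2\lesssim R^{3+O(\al)}$. Let $\tilde\chi$ be a bump function that equals $1$ on $B(\xi_0,c\rho^2)$ and is supported in the doubled ball. Put $G_e=A_e\tilde\chi(D)F_1$.

For $|e-\om|\leq\de$, the rapid decay of the kernels shows that $A_eF=G_e+O(R^{-100})$ on the ball $B=B(x_Q,R^{1/2+\al})$. The spectrum of $G_e$ lies in $\{|\xi\cdot e|\leq4/R\}$. By Bernstein's inequality in the direction $e$,
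$$
a(Q,e)\lesssim R^{-5/2}\int_B|G_e|^2+R^{-100}\lesssim R^{-3+\al}\|G_e\|_2^2+R^{-100}.
$$
For $|\xi|\gtrsim\rho$, the set of $e$ in the cap with $|\xi\cdot e|\leq4/R$ has measure $\lesssim\de^3/(R\rho)\leq R^\al\de^5$. So \eqref{fine} follows from Plancherel's theorem.

By \eqref{count}, at most $R^{O(\al)}\de^{-8+1/40}$ pairs $(Q,\om)$ satisfy $b_1+b_2\gtrsim R^{-\al}$. By \eqref{fine}, for each such pair the set of $e$ with $\om(e)=\om$ for which $Q$ is active has measure $\lesssim R^{O(\al)}\de^5$. In view of \eqref{b12},
$$
\E|Y_e|\lesssim R^{O(\al)}R^{5/2}\de^{-3+1/40}=R^{4-1/80+O(\al)}.
$$
This is (ii), and Lemma \ref{xray} is proved.

\subsection{Proof of Proposition \ref{crit}}\label{sec:end}
Let $u,v$ be as in the definition of $N_e$. A frequency $\xi_1$ of $u$ contributes to $\int Fu\bar v$ only if there is a frequency $\xi_2$ of $v$ such that $\xi=\xi_2-\xi_1$ lies in $B(\xi_0,c\rho^2)$. In that case
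$$
2\xi_1\cdot\xi+|\xi|^2=|\xi_2|^2-|\xi_1|^2=O(1/R),
$$
and so $|\xi_1\cdot\xi_0|\geq|\xi_0|^2/4$. We may discard all other frequencies of $u$. If $c$ is small enough, it follows that $|\xi_1\cdot\theta|\gtrsim\rho$ on the spectrum of $u$, for the normal $\theta$ of every slab in $Z_e$.

Let $W$ equal $|A_eF|^2$ outside $Y_e\cup Z_e$, and $0$ on this set. By \eqref{Ae} and $\|A_eF\|_\infty\lesssim1$,
$$
\Big|\int Fu\bar v\Big|\lesssim\Big(\int|u|^2W\Big)^{1/2}+\int_{Y_e}|uv|+\Big(\int_{Z_e}|u|^2\Big)^{1/2}.
$$
A plate $P$ is covered by cubes of total volume $O(|P|)$, and $W^{5/2}\lesssim W$. So Lemma \ref{xray}(i) and Corollary \ref{linW} show that the first term is $\lessapprox R^{-\al/5}$. We bound the second term by \eqref{bil1} and the third by Lemma \ref{lin}(b). The bounds do not depend on $u,v$, so
$$
N_e(F)\lessapprox R^{-\al/5}+\big(R^{-4+\al}|Y_e|\big)^{1/5}+\big(n(e)R^{-1/2+3\al}\big)^{1/2}.
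$$
By Jensen's inequality and Lemma \ref{xray}(ii), (iii),
$$
\E N_e(F)\lessapprox R^{-\al/5}+R^{-1/400+O(\al)}+R^{-1/10+O(\al)}.
$$
We fix $\al$ so small that the first term dominates. This finishes the proof of Proposition \ref{crit}, and with it the proof of Theorem \ref{wt}. \qed

\section{Summation over scales:\\ proof of Theorem \ref{mult}}\label{sec:mult}

Theorem \ref{mult} is invariant under dilations, so we take $\tau_0=1$. Now $\E$ is the average over $\tau\in[1,2]$ and $e\in S^4$. Let $\|f\|_5=1$, and let $M_{\mu,\nu}(\tau,e)$ be the supremum of $|\int f\cdot\nabla(u\bar v)|$ over $u\in\cF_\mu$ and $v\in\cF_\nu$ of norm at most $1$ in $L^2$.

\begin{proposition}\label{dyadic}
There is an absolute constant $\eta>0$ such that
$$
\E M_{\mu,\nu}\lesssim\mu^\eta(\mu\nu)^{1/2}\qquad\text{for all }\mu\leq\nu\leq c_0 .
$$
\end{proposition}

This implies Theorem \ref{mult}. Indeed, decompose $u$ and $v$ as in \eqref{dec}. The terms involving $u_{\rm hi}$ or $v_{\rm hi}$ are controlled by H\"older's inequality and Sobolev embedding, since $\frac15+\frac12+\frac3{10}=1$. Hence
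$$
\|\dv f\|_{\tau,e}\lesssim1+\sum_{\mu,\nu\text{ dyadic}}(\mu\nu)^{-1/2}M_{\mu,\nu}.
$$
The terms with $\mu>\nu$ reduce to the others by complex conjugation, and $\sum_{\mu\leq\nu}\mu^\eta<\infty$.

\subsection{Whitney decomposition}
We use the decomposition of \cite{TVV}, which was applied to this problem in \cite{HKL,PV}. For dyadic $\rho\in[\nu^{1/2},1]$, take nested partitions of $S^4$ into cells of diameter at most $\rho/10$, such that each ball of radius $\rho$ meets $O(1)$ cells. Start at $\rho=1$ and go down. At scale $\rho$, select each product of cells $\kappa\times\kappa'$ on which $|\om\pm\om'|\geq\rho$ and which is not contained in a product selected earlier. At the last scale $\rho_0\sim\nu^{1/2}$, select all the remaining products.

The selected products partition $S^4\times S^4$. On a product selected at scale $\rho$, one of $|\om-\om'|$ and $|\om+\om'|$ is $O(\rho)$. So each cell has $O(1)$ partners. Let $M^\rho$ be the supremum defining $M_{\mu,\nu}$, restricted to those $u,v$ whose frequencies have directions in $\kappa$ and $\kappa'$, for some product selected at scale $\rho$. By orthogonality and Cauchy--Schwarz,
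\begin{equation}\label{whit}
M_{\mu,\nu}\lesssim\sum_\rho M^\rho .
\end{equation}

\subsection{Localizing the weight}
We claim that there are functions $w_\kappa$, depending on $\rho,\tau,e$ and $f$ but not on $u,v$, such that for each product selected at scale $\rho$ the form $\int f\cdot\nabla(u\bar v)$ equals $\int w_\kappa u\bar v$, and
\begin{equation}\label{wk}
\E\sup_\kappa\|w_\kappa\|_5\lesssim(\rho^2\nu)^{1/5}.
\end{equation}
More precisely, there is one such family for each of the following two cases. We use that the form depends only on $\widehat f$ at differences $\xi=\xi_2-\xi_1$ of frequencies of $v$ and $u$.

\emph{Either $\rho\sim1$, or $|\om-\om'|\lesssim\rho$.} Then $|\xi|\lesssim\rho$. Take
$$
w_\kappa=-\dv A_{e,\nu}\chi(D/\rho)f,
$$
where $\chi$ is a fixed bump function equal to $1$ on a large ball. The symbol $\rho^{-1}\xi\,\chi(\xi/\rho)\widehat\phi(\xi\cdot e/\nu)$ has a kernel of mass $O(1)$, and its mean square is $\lesssim\nu/\rho$. Lemma \ref{avg} gives $\E\|w_\kappa\|_5\lesssim\rho(\nu/\rho)^{1/5}\leq(\rho^2\nu)^{1/5}$.

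\emph{$\rho$ is small and $|\om+\om'|\lesssim\rho$.} Fix $\om_\kappa\in\kappa$. Since $\nu\leq\rho^2$, the difference $\xi$ lies in a box centered at $-2\tau\om_\kappa$, with one side $O(\rho^2)$ in the direction $\om_\kappa$ and the other sides $O(\rho)$. Let $\chi_\kappa$ be a bump function adapted to this box and equal to $1$ on it. Take
$$
w_\kappa=-\dv A_{e,\nu}\chi_\kappa(D)f .
$$
The kernels have mass $O(1)$. At a given $\xi$, only $O(1)$ of the symbols are nonzero. They all vanish unless $||\xi|-2\tau|\lesssim\rho^2$ and $|\xi\cdot e|\leq4\nu$, which has probability $\lesssim\rho^2\nu$. Lemma \ref{avg} gives \eqref{wk}.

\subsection{Summary}
At the last scale, Lemma \ref{lin}(a) and \eqref{wk} give
$$
\E M^{\rho_0}\lesssim\mu^{7/10}\nu^{2/5}\leq\mu^{1/10}(\mu\nu)^{1/2}.
$$
At the other scales the pairs are $\rho$-transverse, and we have two bounds. By \eqref{bil1} and \eqref{wk},
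\begin{equation}\label{first}
\E M^\rho\lessapprox(\mu^3\nu/\rho)^{1/5}(\rho^2\nu)^{1/5}=(\mu\nu)^{1/2}(\mu/\nu)^{1/10}\rho^{1/5}.
\end{equation}
Next, $\cF_\mu\subset\cF_\nu$. Apply Theorem \ref{wt} at scale $1/\nu$ to $g=\dv\chi(D)f$, which satisfies $\|g\|_5\lesssim1$. This gives
\begin{equation}\label{second}
\E M^\rho\lesssim\rho^{-C_1}\nu^{1+\eta_0}=(\mu\nu)^{1/2}(\nu/\mu)^{1/2}\rho^{-C_1}\nu^{\eta_0}.
\end{equation}
Take the geometric mean of \eqref{first} and \eqref{second} with weights $1-t$ and $t$, where $t>0$ is a small absolute constant. The exponent of $\rho$ stays positive, and that of $\mu/\nu$ stays above $1/20$. So
$$
\E M^\rho\lessapprox(\mu\nu)^{1/2}(\mu/\nu)^{1/20}\nu^{t\eta_0}\leq(\mu\nu)^{1/2}\mu^{t\eta_0}.
$$
The sum \eqref{whit} has $O(\log(1/\mu))$ terms. Hence Proposition \ref{dyadic} holds with $\eta=t\eta_0/2$. Theorems \ref{mult} and \ref{main} follow. \qed

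\subsection{The role of the dimension}\label{sec:tools}
Consider the main case $\mu=\nu$, $\rho\sim1$ in $\R^n$, with $f\in L^n$. The Stein--Tomas theorem and averaging bound $\mu^{-1}\E M^\rho$ by $\mu^{(4-n)/(2n)}$. This is the source of the restriction $n\leq4$ in \cite{H}. Bilinear estimates improve the bound to $\mu^{(5-n)/(2n)-\varepsilon}$, which fails for $n=5$ only by the $\varepsilon$. Lemma \ref{xray} shows that the bilinear estimate and the averaging estimate cannot be nearly sharp at the same time, and this decides the five-dimensional case.

For $n\geq6$ the deficit is at least $\mu^{-1/12}$, far more than we gain here. We expect that closing it would require a much stronger Kakeya-type form of Lemma \ref{xray}, which we do not have.

\end{document}
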